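\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{mthm}{Theorem}
\newtheorem{mlem}{Lemma}
\newtheorem{mrem}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{A priori estimates and long-time behavior for fully fractional evolution equations at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nonnegative solutions of the energy-critical master equation
$$(\partial_t-\Delta)^s u=u^{\frac{n+2s}{n-2s}}\quad\mbox{in }\R^n\times(0,T),\qquad 0<s\le1,\quad n>2+2s .$$
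We prove that every finite-time blow-up is of type I. We also prove that every global solution with finite energy data is bounded and converges uniformly, either to zero or to a single steady state. No symmetry or smallness is assumed. For $s=1$ the second result confirms the prediction of Fila and King that positive solutions do not blow up in infinite time when $n\ge5$, and this range of dimensions is sharp.

At the critical exponent, blow-up and rescaling produce a bubble instead of a contradiction. We show that {\em a bubble inside a nonnegative solution cannot shrink}, whatever the solution does far away. The proof combines a sign property of the heat kernel with an estimate for the linearized equation in $L^1$ with respect to time.
\end{abstract}

\textbf{Mathematics subject classification (2020):} 35R11; 35K58; 35B33; 35B44; 35B45.
\medskip

\textbf{Keywords:} master equations, critical exponent, a priori estimates, type I blow-up, convergence to steady states

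\section{Introduction}

This paper is about nonnegative solutions of
\begin{equation}\label{eq}
(\partial_t-\Delta)^s u=u^p\quad\mbox{in }\R^n\times(0,T),\qquad p=\frac{n+2s}{n-2s},
\end{equation}
where $0<s\le1$ and $0<T\le\infty$. For $s<1$ the operator is the fully fractional heat operator
$$(\partial_t-\Delta)^s u(x,t)=\frac{1}{(4\pi)^{n/2}|\Gamma(-s)|}\int_{-\infty}^t\int_{\R^n}\frac{u(x,t)-u(x',\tau)}{(t-\tau)^{\frac n2+1+s}}\,e^{-\frac{|x-x'|^2}{4(t-\tau)}}\,dx'\,d\tau ,$$
which arises from random walks with coupled jumps and waiting times. It acts as $(-\Delta)^s$ on functions of $x$ and as the Marchaud derivative on functions of $t$. For $s=1$, \eqref{eq} is the energy-critical heat equation.

By a {\em solution} we mean a function $u\ge0$ which is bounded and continuous on $\R^n\times(-\infty,t]$ for every $t<T$ and satisfies \eqref{eq} classically. Its values for $t\le0$ are the data. They enter only through the value $U_0$ at $t=0$ of the extension of $u$, which is recalled in Section 2. We say that the data have {\em finite energy} if $U_0$ tends to zero at infinity and its Dirichlet integral $D=\int|\nabla U_0|^2dm$ is finite. This is the case if $u(\cdot,t)=u_0\in\dot H^s\cap C_0(\R^n)$ for $t\le0$. When $s=1$, $U_0$ is simply $u(\cdot,0)$.

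The positive steady states of \eqref{eq} are the {\em bubbles}
$$W_{\mu,\xi}(x)=\mu^{-\beta}W\Big(\frac{x-\xi}{\mu}\Big),\qquad W(x)=\frac{c_{n,s}}{(1+|x|^2)^{\beta}},\qquad \beta=\frac{n-2s}{2}=\frac{2s}{p-1},$$
with $\mu>0$ and $\xi\in\R^n$.
\medskip

\leftline{\bf\large The a priori estimates}
\medskip

Chen, Guo and Li \cite{CGL} showed that local bounds on nonnegative solutions of master equations control their local H\"older norms. This made blow-up and rescaling available on unbounded domains, and they obtained a priori estimates for powers below the Fujita exponent $\frac{n+2}{n+2-2s}$. Guo, Ouyang and Xie \cite{GOX} have since reached every power below $\frac{n+2s}{n-2s}$, the analogue of Quittner's theorem \cite{Q} for $s=1$. In all these arguments a large solution is rescaled to a bounded entire one, which a Liouville theorem excludes.

At the critical exponent this scheme stops, because the rescaled solutions may converge to a bubble. Solutions do concentrate in this way, as the case $s=1$ shows.

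{\em Without a sign condition}, there is type II blow-up in finite time for $n=5,6$ \cite{DMW5,H}, and there is blow-up in infinite time for $n\ge7$ \cite{DMW7}.

{\em For positive solutions}, blow-up in infinite time occurs in bounded domains \cite{CPM}, and also in $\R^3$ and $\R^4$ \cite{DMW3,WZZ}. On the basis of formal asymptotics, Fila and King \cite{FK} predicted that it does not occur in $\R^n$ for $n\ge5$. Finite-time blow-up is of type I for radial solutions \cite{MM}, and Wang and Wei \cite{WW} removed the symmetry assumption for $n\ge7$. For $n\ge7$ the dynamics have also been classified near one bubble \cite{CMR} and in the radial class \cite{KM}.

For $s<1$, Sire, Wei, Wu and Ye \cite{SWWY} developed the Giga--Kohn theory up to and including the critical exponent, with a type I bound as a hypothesis. One is thus led to ask:
\smallskip

{\em Do nonnegative solutions in the whole space still satisfy a priori estimates at the critical exponent, where the Liouville theorem fails?}
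\smallskip

We show that they do when $n>2+2s$.

\begin{mthm}[Finite time]\label{T1}
Let $0<s\le1$ and $n>2+2s$. Every solution of \eqref{eq} with $T<\infty$ satisfies
$$\sup_{0<t<T}\,(T-t)^{\frac{s}{p-1}}\,\|u(\cdot,t)\|_{L^\infty(\R^n)}<\infty .$$
\end{mthm}

\begin{mthm}[Infinite time]\label{T2}
Let $0<s\le1$ and $n>2+2s$, and let $u$ be a solution of \eqref{eq} with finite energy data. There is $C=C(n,s,D)$ such that
\begin{equation}\label{main}
\|u(\cdot,t)\|_{L^\infty(\R^n)}\le C\Big(\|U_0\|_{L^\infty}+(T-t)^{-\frac{s}{p-1}}\Big),\qquad 0<t<T,
\end{equation}
where the last term is absent if $T=\infty$. Moreover, if $T=\infty$, then $u(\cdot,t)$ converges uniformly in $\R^n$ as $t\to\infty$, either to $0$ or to one bubble $W_{\mu,\xi}$.
\end{mthm}

So a nonnegative solution with finite energy data has exactly three possible fates: type I blow-up, decay to zero, or convergence to a single steady state. Both theorems come from a local estimate. It involves the supremum $\Lambda$ of the Gaussian-weighted energies of the solution, a scale-invariant number defined in \eqref{Lambda}.

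\begin{mthm}[Local estimate]\label{T3}
Let $0<s\le1$ and $n>2+2s$, and let $u$ be a solution of \eqref{eq} with $\Lambda<\infty$. There is $C=C(n,s,\Lambda)$ such that, whenever $x_0\in\R^n$, $r>0$ and $r^2\le t\le T-r^2$,
$$\sup_{B_r(x_0)}u(\cdot,t)\le C\Big(\sup_{B_{2r}(x_0)\times(0,r^2]}u+r^{-\beta}\Big).$$
\end{mthm}

\begin{mrem}
For $s=1$ and $n\ge7$, Theorem \ref{T1} is the result of \cite{WW}. The proof below is different, and it also covers $s<1$ and the dimension $n=6$. To our knowledge, Theorem \ref{T2} is new even for the heat equation. Since \eqref{main} passes to increasing limits of global solutions, it shows in particular that the threshold solutions considered in \cite{FK} are global and bounded for $n\ge5$ and finite energy data.
\end{mrem}

\begin{mrem}
For $s=1$ the condition $n>2+2s$ reads $n\ge5$, and Theorem \ref{T2} is false for $n=3,4$ by \cite{DMW3,WZZ}. The sign condition cannot be dropped from either theorem, by \cite{DMW5,H,DMW7}. We prove nothing here for $n\le2+2s$, and we do not know whether the constant in \eqref{main} can be chosen independent of $D$.
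\end{mrem}

\leftline{\bf New ideas involved in the proof}
\smallskip

Suppose that $u$ stays close to a slowly moving bubble, in a fixed large ball, for a very long time. We want to show that the scale $\mu(t)$ of the bubble cannot decrease. That positivity fixes the sign of the interaction between a bubble and its surroundings is Schoen's observation for the Yamabe problem \cite{S}, and it also underlies \cite{WW}. The difficulty is to sum the errors over an arbitrarily long time, while other bubbles may appear and disappear outside the ball.

We do not describe the solution outside the ball at all. Wherever $u^p$ exceeds the nonlinearity of the bubble there, the excess is treated as an unknown {\em nonnegative} source. Its effect on $\mu$ is measured against a weight that changes sign, but the heat kernel removes this change of sign.

\begin{mlem}[Heat kernel inequality]\label{L1}
Let $g=W^p\big(p\,\frac{|x|^2-1}{|x|^2+1}-\frac12\big)$. There are $R_0\ge1$ and $\tau_0>0$ such that, for all $R\ge R_0$,
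$$e^{\tau\Delta}\big(g\one_{B_R}\big)(x)\ge0\qquad\mbox{if }\ |x|\ge R_0\ \mbox{ or }\ \tau\ge\tau_0 .$$
\end{mlem}

Consequently the total increase of $\mu$ controls the outer influence in $L^1$ with respect to time. We then show that the outer influence controls all other errors in the same norm. For this we let the parameters of the bubble follow a relaxation equation. The linearized problem becomes a convolution equation in time, whose kernel is integrable precisely because $n>2+2s$, and Wiener's lemma inverts it. The use of an operator-valued Wiener lemma follows \cite{BP,BG}.

It follows that a solution cannot double its height without dissipating a fixed amount of energy. The monotonicity formula of Giga and Kohn \cite{GK} then bounds the number of doublings.
\medskip

\leftline{\bf The organization of this paper}
\smallskip

Section 2 contains the integral representation, the energy, and a compactness lemma. In Section 3 we prove Lemma \ref{L1} and the linear estimate. Section 4 shows that bubbles do not shrink. Theorems \ref{T1}--\ref{T3} are proved in Section 5.

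\section{Preliminaries}

From now on $n>2+2s$, that is, $\beta>1$. We write $\jx=(1+|x|^2)^{1/2}$ and $\gamma(\tau)=\tau^{s-1}/\Gamma(s)$, and we denote the kernel of $e^{\tau\Delta}$ by $\Phi_\tau$. Put
$$\G f(t)=\int_0^\infty\gamma(\tau)e^{\tau\Delta}f(t-\tau)\,d\tau,\qquad J(\tau)=\int_\tau^\infty\gamma(\sigma)e^{\sigma\Delta}\,d\sigma,\qquad I=J(0)=(-\Delta)^{-s}.$$
The symbol $*$ denotes convolution in time, with kernels extended by zero to $\tau<0$.

\subsection{Integral representation of solutions}

For $s<1$, let $X=(x,y)\in\Omega=\R^n\times(0,\infty)$ and $dm=c_sy^{1-2s}dx\,dy$, where $c_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. The extension
$$U(\cdot,y,t)=\frac{y^{2s}}{4^s\Gamma(s)}\int_0^\infty e^{-\frac{y^2}{4\tau}}\,e^{\tau\Delta}u(\cdot,t-\tau)\,\frac{d\tau}{\tau^{1+s}}$$
is nonnegative and has trace $u$ on $y=0$. For $0<t<T$ it solves (see \cite{NS,ST,FP})
\begin{equation}\label{ext}
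U_t=y^{2s-1}\operatorname{div}(y^{1-2s}\nabla U),\qquad -c_s\lim_{y\to0}y^{1-2s}U_y=u^p .
\end{equation}
Let $S(\tau)$ be the semigroup of \eqref{ext} with zero flux. Its kernel with respect to $m$ is the product of $\Phi_\tau$ and a Bessel heat kernel. Between $(x,y)$ and $(x',0)$ it equals $\gamma(\tau)e^{-y^2/4\tau}\Phi_\tau(x-x')$.

For $s=1$ we take $\Omega=\R^n$, $dm=dx$, $U=u$ and $S(\tau)=e^{\tau\Delta}$, and we read $y=0$ in all formulas.

In both cases Duhamel's formula gives, for $0\le t_0<t<T$,
\begin{equation}\label{duh}
U(t)=S(t-t_0)U(t_0)+\int_0^{t-t_0}\gamma(\tau)e^{-\frac{y^2}{4\tau}}e^{\tau\Delta}u^p(t-\tau)\,d\tau .
\end{equation}
On $y=0$ this becomes
\begin{equation}\label{rep}
u(t)=\G\big[u^p\one_{\{t>t_0\}}\big](t)+e^{(t-t_0)\Delta}b\qquad\mbox{for some } b=b_{t_0,t}\ge0 .
\end{equation}
By the usual bootstrap (see \cite{ST,GOX}), $U_t$, $\nabla_xU$ and $U_y/(1+y^{2s-1})$ are bounded on compact subintervals of $(0,T)$. The equation is invariant under translations and under $U\mapsto\lambda^\beta U(\lambda X,\lambda^2t)$.

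\subsection{The energy}

Fix $X_0=(x_0,0)$ and a finite $T_0\in(0,T]$. With $\tau=T_0-t$ and $\rho=e^{-|X-X_0|^2/4\tau}$, set
$$\E_{x_0,T_0}(t)=\int_\Omega\Big(\frac12|\nabla U|^2+\frac{\beta}{4\tau}U^2\Big)\rho\,dm-\frac1{p+1}\int_{\R^n}u^{p+1}\rho\,dx ,$$
and define
\begin{equation}\label{Lambda}
\Lambda=\sup\big\{\E_{x_0,T_0}(t):\ x_0\in\R^n,\ 0<t<T_0\le T\big\}.
\end{equation}
Since $p$ is critical, $\Lambda$ is invariant under scaling. The next lemma is the Giga--Kohn argument \cite{GK}; see \cite{SWWY} for the monotonicity formula with $s<1$.

\begin{lemma}\label{energy}
For $\E=\E_{x_0,T_0}$ we have
\begin{equation}\label{mono}
\E'(t)=-\int_\Omega\Big|U_t-\frac{(X-X_0)\cdot\nabla U+\beta U}{2\tau}\Big|^2\rho\,dm,\qquad 0\le\frac1\tau\int_\Omega U^2\rho\,dm\le C\,\E(t).
\end{equation}
In particular,
\begin{equation}\label{avg}
\big(S(L)U(t)\big)(x_0,0)\le C\Lambda^{1/2}L^{-\beta/2}\qquad\mbox{for }0<L\le T-t .
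\end{equation}
\end{lemma}

\begin{proof}
Let $Y=(X-X_0)/\sqrt\tau$, $\sigma=-\log\tau$ and $\mathcal U=\tau^{\beta/2}U$. Then $\mathcal U$ satisfies \eqref{ext} in the variables $(Y,\sigma)$, with $-\frac12Y\cdot\nabla\mathcal U-\frac\beta2\mathcal U$ added to the right side of the first equation. Let $\|\cdot\|_\rho$ be the norm of $L^2(e^{-|Y|^2/4}dm)$ and put $\mathcal Y=\|\mathcal U\|_\rho^2=\tau^{-1}\int U^2\rho\,dm$. Testing with $\mathcal U_\sigma$ and with $\mathcal U$ gives
$$\E_\sigma=-\|\mathcal U_\sigma\|_\rho^2,\qquad \mathcal Y_\sigma=(p-1)\Big(\|\nabla\mathcal U\|_\rho^2+\frac\beta2\mathcal Y\Big)-2(p+1)\E\ \ge\ s\mathcal Y-2(p+1)\E .$$
The first identity is the one in \eqref{mono}.

Suppose that $\E<0$ at some time. From then on $\mathcal Y_\sigma\ge2(p+1)|\E|$ and
$$|\E|_\sigma\ge\frac{\mathcal Y_\sigma^2}{4\mathcal Y}\ge\frac{p+1}2\,|\E|\,\frac{\mathcal Y_\sigma}{\mathcal Y}.$$
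Hence $\mathcal Y_\sigma\ge c\mathcal Y^{(p+1)/2}$, and $\mathcal Y$ becomes infinite at a finite $\sigma$, which is impossible. So $\E\ge0$. It follows that $\int^\infty\|\mathcal U_\sigma\|_\rho^2d\sigma<\infty$, and $\mathcal Y$ grows at most linearly. If $s\mathcal Y>2(p+1)\E$ at some time, then $\mathcal Y$ would grow exponentially. This proves \eqref{mono}. Finally, \eqref{avg} follows from the Cauchy--Schwarz inequality with $T_0=t+L$.
\end{proof}

We shall use two situations in which $\Lambda$ is finite.

If $T<\infty$, then $\Lambda<\infty$ after moving the initial time to $T/2$. This follows from monotonicity and the bounds on $U(T/2)$ and its gradient.

If the data have finite energy, then
\begin{equation}\label{LD}
\Lambda\le CD .
\end{equation}
Indeed, $S(t)$ does not increase the Dirichlet integral. For $t_0=0$, the last term of \eqref{duh} and its gradient tend to zero in $L^2(\rho\,dm)$ as $t\to0$. So \eqref{LD} follows from monotonicity and Hardy's inequality $\int U_0^2|X-X_0|^{-2}dm\le\beta^{-2}D$.

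\subsection{Bubbles}

Every locally bounded solution $w\ge0$ of $w=I(w^p)$ belongs to
$$\mathcal S=\{0\}\cup\{W_{\mu,\xi}:\mu>0,\ \xi\in\R^n\},$$
by \cite{CLO,Li}. Put $V=pW^{p-1}$, which is a constant multiple of $\jx^{-4s}$, and
$$Z_0=\partial_\mu W_{\mu,0}\big|_{\mu=1}=\beta W\,\frac{|x|^2-1}{|x|^2+1},\qquad Z_i=-\partial_iW\quad(1\le i\le n).$$
Then $Z_a=I(VZ_a)$ for $0\le a\le n$. Differentiating $\int W_{\mu,0}^p=\mu^\beta\int W^p$ gives
\begin{equation}\label{mass}
\int VZ_0=\beta\int W^p .
\end{equation}

Under stereographic projection and division by $W$, the space $L^1(W^pdx)$ becomes $L^1(\mathbb S^n)$. The operator $\phi\mapsto I(V\phi)$ becomes convolution with a multiple of $|\zeta-\zeta'|^{-2\beta}$. Young's inequality and the Funk--Hecke formula then give the following facts for $\phi\in L^1(W^pdx)$; the second is the nondegeneracy of the bubble \cite{DPS}.
\begin{itemize}
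\item[(N1)] If $|\phi|\le I(V|\phi|)$, then $|\phi|\le CW$.
\item[(N2)] If $\phi=I(V\phi)$, then $\phi$ is a linear combination of $Z_0,\dots,Z_n$.
\end{itemize}

Fix $Y_a\in C_c^\infty(B_1)$ with $\int Y_aZ_b=\delta_{ab}$, and let $\Pi_a\phi=\int Y_a\phi$ and $\Pi=(\Pi_0,\dots,\Pi_n)$. By the inverse function theorem, the bubbles near $W$ can be labelled $W^z$, with $z=(z_0,\dots,z_n)$ small, so that $\Pi(W^z-W)=z$. The scale of $W^z$ is $\mu=1+z_0+O(|z|^2)$, and
\begin{equation}\label{chart}
\big|p(W^z)^{p-1}-V\big|\le C|z|V,\qquad \big|\partial_{z_a}(W^z)^p-VZ_a\big|\le C|z|W^p .
\end{equation}

\subsection{Compactness}

As in \cite{CGL}, a local bound on a nonnegative solution is enough for compactness.

\begin{lemma}\label{comp}
Let $R_k\to\infty$, and let $U_k$ be solutions on $(-R_k^2,R_k^2)$ with uniformly bounded $\Lambda$. Assume that $u_k\le M$ on $B_{R_k}\times(-R_k^2,0]$. Then a subsequence of $U_k$ converges locally uniformly on $\overline\Omega\times(-\infty,0]$. If the limit is independent of $t$ on an interval of positive length, then its trace on that interval belongs to $\mathcal S$.
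\end{lemma}

\begin{proof}
Fix $L>1$ and use \eqref{duh} with $t_0=-L$ and $1-L\le t\le0$. By \eqref{mono}, $U_k(-L)$ is bounded in $L^2(e^{-|X|^2/8L}dm)$. The kernel of $S(\tau)$ at a point $X$ is an element of the dual space that depends continuously on $(X,\tau)\in\overline\Omega\times(0,L]$. So the first term of \eqref{duh} is locally bounded and equicontinuous.

Next, apply $S(3L)$ to \eqref{duh} at $t=0$ and use \eqref{avg}. This gives
$$\int_{-L}^0\int_{\R^n}u_k^p\,e^{-|x|^2/12L}\,dx\,dt\le C_L .$$
Hence the part of the source outside $B_R$ contributes little to \eqref{duh} when $R$ is large, locally uniformly in $X$ and uniformly in $k$. The part inside $B_R$ is bounded by $M^p$. Its contribution is equicontinuous, because the kernel is integrable in $(x,\tau)$ and depends continuously on $y$ in $L^1$.

Thus a subsequence converges. The same tail bounds show that the limit $U$ satisfies \eqref{duh} and \eqref{avg}. If $U$ is independent of $t$ on an interval of length greater than $\epsilon>0$, we iterate \eqref{duh} with step $\epsilon$ to get
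$$u=\big(S(j\epsilon)U\big)(\cdot,0)+\int_0^{j\epsilon}\gamma(\tau)e^{\tau\Delta}u^p\,d\tau,\qquad j=1,2,\dots$$
Letting $j\to\infty$ and using \eqref{avg}, we obtain $u=I(u^p)$.
\end{proof}

\section{Estimates for the linearized equation}

\subsection{The heat kernel inequality}

\begin{proof}[Proof of Lemma \ref{L1}]
We have $\beta g=VZ_0-\frac\beta2W^p$, so $\int g>0$ by \eqref{mass}. The function $g$ is radial, negative for $|x|<r_0$ and positive for $|x|>r_0$, for some $r_0>0$. Choose $R_1>r_0$ with $\int_{B_{R_1}}g>0$. Since $g>0$ outside $B_{R_1}$, it suffices to prove the inequality for $g\one_{B_{R_1}}$ and to take $R_0\ge R_1$.

Let $\Theta(r)$ be the mean of $e^{r\zeta_1}$ over $\zeta\in\mathbb S^{n-1}$. It satisfies $\Theta'(r)/\Theta(r)\ge c\min\{r,1\}$ for $r\ge0$. We have
$$e^{\tau\Delta}(g\one_{B_{R_1}})(x)=\Phi_\tau(x)\int_{B_{R_1}}g(x')\,e^{-\frac{|x'|^2}{4\tau}}\,\Theta\Big(\frac{|x||x'|}{2\tau}\Big)dx' .$$
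Because $g$ changes sign only once, any nondecreasing radial factor in this integral can be replaced by its value at $r_0$ without increasing the integral.

Choose $\tau_0$ so that $\int_{B_{R_1}}g\,e^{-|x'|^2/4\tau}dx'>0$ for all $\tau\ge\tau_0$. For these $\tau$ we apply the remark to the factor $\Theta$ and are done.

For $\tau\le\tau_0$ we apply it to $r\mapsto e^{-r^2/4\tau}\Theta(|x|r/2\tau)$. The logarithmic derivative of this function is at least
$$\frac1{2\tau}\Big(c|x|\min\Big\{\frac{|x|r}{2\tau},1\Big\}-r\Big).$$
This is nonnegative on $[0,R_1]$ once $c|x|^2\ge2\tau_0$ and $c|x|\ge R_1$.
\end{proof}

\subsection{An estimate in $L^1$ with respect to time}

Let $\omega=\jx^{-n-s}$ and $\X=L^1(\R^n,\omega\,dx)$, with norm $\|\cdot\|$. For functions of $(x,t)$ put $\tn{f}=\int_\R\|f(t)\|\,dt$. The standard bounds for the heat kernel give
\begin{equation}\label{w1}
J(\tau)\omega\le C\min\{\jx^{-2\beta},\tau^{-\beta}\},\qquad V\jx^{-2\beta}\le CW^p\le C\jx^{-s}\omega ,
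\end{equation}
and
\begin{equation}\label{w2}
\|J(\tau)f\|\le C(1+\tau)^{-\beta}\qquad\mbox{if }|f|\le W^p .
\end{equation}
By Fubini's theorem and \eqref{w1},
\begin{equation}\label{w3}
\tn{\G f}\le C\iint|f|\,\jx^{-2\beta}dx\,dt,\qquad\mbox{and so}\qquad \tn{\G(Vf)}\le C\iint|f|\,W^pdx\,dt .
\end{equation}

The linearization of our problem will be convolution with the operators
$$K(\tau)\phi=\gamma(\tau)e^{\tau\Delta}(V\phi)-\sum_{a=0}^n(\Pi_a\phi)\,J(\tau)(VZ_a),\qquad\tau>0 .$$

\begin{lemma}\label{lin}
The kernel $K$ belongs to $L^1(\R;\mathcal B(\X))$. For every $v\in L^1(\R;\X)$,
\begin{equation}\label{inv}
\tn{v}\le C\tn{v-K*v},
\end{equation}
and
\begin{equation}\label{zero}
\iint VZ_0\,(v-K*v)\,dx\,dt=m_0\int_\R\Pi_0v\,dt ,
\end{equation}
where $m_0>0$ depends only on $n$ and $s$.
\end{lemma}

\begin{proof}
{\em Step 1. Integrability.} We have $e^{\tau\Delta}\omega\le C\omega$ for $\tau\le1$, and $e^{\tau\Delta}\omega\le C\tau^{s/2}(\sqrt\tau+|x|)^{-n-s}$ for $\tau\ge1$. Since $n+s\ge4s$, the norm of $\phi\mapsto e^{\tau\Delta}(V\phi)$ on $\X$ is at most
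$$\sup_x\frac{V\,e^{\tau\Delta}\omega}{\omega}\le C(1+\tau)^{-3s/2}.$$
Multiplied by $\gamma(\tau)$, this is integrable. The second part of $K$ is integrable by \eqref{w2}, since $\beta>1$.

The operators $K(\tau)$ are norm continuous for $\tau>0$. They are compact, because $V$ vanishes at infinity. Hence $\widehat K(\nu)=\int e^{-i\nu\tau}K(\tau)\,d\tau$ is compact on the complexification of $\X$ for each $\nu\in\R$.

{\em Step 2. The frequency zero.} We have
$$\widehat K(0)\phi=I(V\phi)-\sum_a(\Pi_a\phi)\,s(-\Delta)^{-s-1}(VZ_a).$$
Pairing with $VZ_b$ and using $I(VZ_b)=Z_b$, we get
\begin{equation}\label{pair}
\int VZ_b\,\big(\phi-\widehat K(0)\phi\big)=m_b\,\Pi_b\phi,\qquad m_b=s\int VZ_b\,(-\Delta)^{-s-1}(VZ_b)>0 .
\end{equation}
The terms with $a\ne b$ vanish by parity. Taking $b=0$ and $\phi=\int v\,dt$ gives \eqref{zero}.

If $\phi=\widehat K(0)\phi$, then \eqref{pair} gives $\Pi\phi=0$. Thus $\phi=I(V\phi)$, and $\phi=0$ by (N2).

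{\em Step 3. Nonzero frequencies.} Let $\nu\ne0$ and $G_\nu=\int_0^\infty e^{-i\nu\tau}\gamma(\tau)e^{\tau\Delta}d\tau=(i\nu-\Delta)^{-s}$. The Fourier transform of $J$ is $(I-G_\nu)/(i\nu)$. So $\phi=\widehat K(\nu)\phi$ is equivalent to
$$\psi=G_\nu(V\psi),\qquad\mbox{where}\quad\psi=\phi+\frac1{i\nu}\sum_a(\Pi_a\phi)Z_a .$$
Then $|\psi|\le I(V|\psi|)$, so $|\psi|\le CW$ by (N1). By Plancherel's theorem,
$$\int V|\psi|^2dx=(2\pi)^{-n}\int\big|\widehat{V\psi}(\eta)\big|^2\,(i\nu+|\eta|^2)^{-s}\,d\eta .$$
The left side is real, while the imaginary part of $(i\nu+|\eta|^2)^{-s}$ has a strict sign. Therefore $\psi=0$. Applying $\Pi$ gives $(1+\frac1{i\nu})\Pi\phi=0$, and so $\phi=0$.

{\em Step 4. Inversion.} By the Fredholm alternative, $1-\widehat K(\nu)$ is invertible for every real $\nu$. We now use the operator-valued Wiener lemma \cite{BP,BG}: {\em if $K\in L^1(\R;\mathcal B(\X))$ and $1-\widehat K(\nu)$ is invertible for all $\nu\in\R$, then $v\mapsto v-K*v$ has a bounded inverse on $L^1(\R;\X)$.} This is \eqref{inv}.
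\end{proof}

\section{Estimates near a bubble}

\subsection{A bubble cannot shrink}

The next proposition is the main step. It assumes no bound on the lengths $T_k$, and no upper bound on the solutions away from the bubble.

\begin{proposition}\label{key}
There are $\delta,C_0>0$, depending only on $n$ and $s$, with the following property. Let $u_k$ be solutions on $[-A_k,T_k]$, where $A_k\to\infty$ and $T_k>0$. Let $z^k:[-A_k,T_k]\to\R^{n+1}$ satisfy
$$|z^k|\le\delta,\qquad \dot z^k=\Pi\big(u_k-W^{z^k}\big),$$
and suppose that
\begin{equation}\label{close}
\sup_{-A_k\le t\le T_k}\big\|u_k(t)-W^{z^k(t)}\big\|_{L^\infty(B_R)}\to0\qquad\mbox{for every }R .
\end{equation}
Then, as $k\to\infty$,
$$\int_0^{T_k}|\dot z^k|\,dt\le C_0\big(z^k_0(T_k)-z^k_0(0)\big)+o(1).$$
\end{proposition}

\begin{proof}
Fix $R\ge R_0$ and $A\ge\max\{1,\tau_0\}$. Below, $C$ depends only on $n$ and $s$, while $o(1)$ tends to zero as $k\to\infty$ with $R$ and $A$ fixed. We drop the index $k$ from $u_k$ and $z^k$, and we write
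$$\phi=u-W^z,\qquad F=(W^z)^p,\qquad \chi=\one_{\{0<t<T_k\}},\qquad \chi_-=\one_{\{-A<t<0\}} .$$

{\em Step 1. Decomposition.} Split
$$u^p-F=N+Q,\qquad N=(u^p-F)_+\one_{\{|x|\ge R\}}\ge0 .$$
In $B_R$, \eqref{chart} and \eqref{close} apply. Outside $B_R$ we use the convexity of $u\mapsto u^p$. This gives
\begin{equation}\label{Q}
|Q-V\phi|\le(C\delta+o(1))V|\phi|\ \mbox{ in }B_R,\qquad |Q|\le CV\phi_-\ \mbox{ outside }B_R .
\end{equation}
Since $|Q|\le F\le CW^p$ outside $B_R$, \eqref{close} also gives
\begin{equation}\label{small}
\sup_t\big(\|Q(t)\|_{L^1(\R^n)}+|\dot z(t)|\big)=o(1).
\end{equation}

We have $IF=W^z$ and $J'(\tau)=-\gamma(\tau)e^{\tau\Delta}$. An integration by parts in time yields
$$\G\big[F\one_{\{t>-A\}}\big](t)=W^{z(t)}-J(t+A)F(-A)-\int_{-A}^tJ(t-t')\dot F(t')\,dt' .$$
Insert this in \eqref{rep} with $t_0=-A$. For $0<t<T_k$ we obtain $\phi=h+v+e$, where
\begin{align*}
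h&=\G\big[N\one_{\{t>-A\}}\big]+e^{(t+A)\Delta}b\ \ge0,\\
v&=\G[Q\chi]-J*(\dot F\chi),\\
e&=\G[Q\chi_-]-J*(\dot F\chi_-)-J(t+A)F(-A).
\end{align*}
The formula for $v$ defines it for all $t\in\R$, with $v=0$ for $t<0$. We extend $h$ and $e$ by zero outside $(0,T_k)$. Since $h\ge0$,
\begin{equation}\label{neg}
\phi_-\le|v|+|e|\qquad\mbox{for }0<t<T_k .
\end{equation}

Set
$$B_h=\int_0^{T_k}\!\!\int_{B_R}h\,W^p\,dx\,dt,\qquad B=B_h+\tn{v}.$$
Both numbers are finite. We call a quantity {\em negligible} if its absolute value is at most
\begin{equation}\label{negl}
C\Big(\delta+R^{-s}+(R^2/A)^\beta+A^{1-\beta}+o(1)\Big)B+CA^{1-\beta}+o(1).
\end{equation}
A function is negligible if its norm $\tn{\cdot}$ is.

By \eqref{w2}, \eqref{w3} and \eqref{small}, we have $\tn e\le CA^{1-\beta}+o(1)$. So $e$ is negligible. Since $\dot z=\Pi\phi$ and $\Pi$ only sees $B_1$,
\begin{equation}\label{ctrl}
\int_0^{T_k}|\dot z|\,dt+\int_0^{T_k}\!\!\int_{B_R}|\phi|\,W^p\,dx\,dt\le CB+CA^{1-\beta}+o(1).
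\end{equation}

{\em Step 2. The function $v\one_{\{t>T_k\}}$ is negligible.} The sources $Q\chi$ and $\dot F\chi$ at times in $(T_k-A,T_k)$ contribute $o(1)$ to its norm, by \eqref{small}. The sources at earlier times contribute at most
$$\int_0^{T_k}\!\!\int|Q|\,J(A)\omega\,dx\,dt+CA^{1-\beta}\int_0^{T_k}|\dot z|\,dt .$$
By \eqref{w1}, \eqref{Q} and \eqref{neg}, the first integrand is at most $C(R^2/A)^\beta|\phi|W^p$ in $B_R$, and at most $CR^{-s}(|v|+|e|)\omega$ outside $B_R$. The claim now follows from \eqref{ctrl}.

{\em Step 3. The linear equation.} Put $\psi=v+h\one_{B_R}$. For $0<t<T_k$ we have $\psi=\phi-e$ in $B_R$, and $\psi=v$ outside $B_R$. Hence \eqref{Q} and \eqref{neg} give
$$|Q-V\psi|\le(C\delta+o(1))V|\phi|\one_{B_R}+CV|v|\one_{\{|x|\ge R\}}+CV|e| .$$
Similarly, \eqref{chart} and $\dot z=\Pi\psi+\Pi e$ give
$$\Big|\dot F-\sum_a(\Pi_a\psi)VZ_a\Big|\le C\big(\delta|\dot z|+\|e\|\big)W^p .$$
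By \eqref{w1}--\eqref{w3} and \eqref{ctrl}, it follows that $v-K*(\psi\chi)$ is negligible. Moreover, $\psi-\psi\chi=v\one_{\{t>T_k\}}$ is negligible by Step 2. Therefore
\begin{equation}\label{E}
E:=v-K*\psi\quad\mbox{is negligible.}
\end{equation}

We can write \eqref{E} as $v-K*v=K*(h\one_{B_R})+E$. By \eqref{w2} and \eqref{w3}, $\tn{K*(h\one_{B_R})}\le CB_h$, with $C$ independent of $R$. So \eqref{inv} gives
\begin{equation}\label{B1}
B\le CB_h+\mbox{negligible}.
\end{equation}

{\em Step 4. The sign.} We can also write \eqref{E} as $\psi-K*\psi=h\one_{B_R}+E$. Since $|VZ_0|\le C\omega$, \eqref{zero} gives
$$m_0\int_\R\Pi_0\psi\,dt=\int_0^{T_k}\!\!\int_{B_R}h\,VZ_0\,dx\,dt+\mbox{negligible}.$$
By Step 2 and $\dot z=\Pi\psi+\Pi e$, the left side equals $m_0(z_0(T_k)-z_0(0))$ up to a negligible quantity.

For each $t\in(0,T_k)$, the function $h(t)$ is a superposition of functions $e^{\tau\Delta}f$ with $f\ge0$. In each of them, either $f$ is supported in $\{|x|\ge R_0\}$ or $\tau\ge\tau_0$. By Lemma \ref{L1} and the symmetry of the heat kernel, $\int_{B_R}h\,g\,dx\ge0$. This means that
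$$\int_{B_R}h\,VZ_0\,dx\ge\frac\beta2\int_{B_R}h\,W^p\,dx .$$
Consequently,
\begin{equation}\label{B2}
\frac\beta2B_h\le m_0\big(z_0(T_k)-z_0(0)\big)+\mbox{negligible}.
\end{equation}

Combine \eqref{B1} and \eqref{B2}. Take $\delta$ small and $R$ large, in terms of $n$ and $s$ only. For all large $A$, and then all large $k$, the multiple of $B$ in \eqref{negl} can be absorbed. Using \eqref{ctrl} once more, we arrive at
$$\int_0^{T_k}|\dot z|\,dt\le C_0\big(z_0(T_k)-z_0(0)\big)+CA^{1-\beta}+o(1).$$
Since $\beta>1$ and $A$ is arbitrarily large, the proposition follows.
\end{proof}

\subsection{The highest bubble was already there}

\begin{proposition}\label{back}
Let $u_k$ be solutions on $[-T_k,0]$ with $u_k(0,0)\to W(0)$. Assume that
\begin{itemize}
\item[(P)] whenever $t_k,\tilde t_k\in[-T_k,0]$ and $t_k-\tilde t_k$ is bounded, every subsequence has a further subsequence along which $u_k(t_k)$ and $u_k(\tilde t_k)$ converge locally uniformly to one and the same $w\in\mathcal S$, and $w\le W(0)$.
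\end{itemize}
Then $u_k(t_k)\to W$ locally uniformly, for every choice of $t_k\in[-T_k,0]$.
\end{proposition}

\begin{proof}
The only element $w$ of $\mathcal S$ with $w\le W(0)=w(0)$ is $W$. Hence $u_k(\cdot,0)\to W$.

Suppose that the conclusion fails. Then for every sufficiently small $d>0$ there are, along a subsequence, last times $t_k'\in[-T_k,0)$ at which
$$\|u_k(t_k')-W\|_{L^\infty(B_1)}=d .$$
By (P), $t_k'\to-\infty$. Any limit of $u_k(t_k)$ with $t_k\in[t_k',0]$ is an element of $\mathcal S$ within distance $d$ of $W$ on $B_1$. It is therefore some $W^z$ with $|z|\le\delta(d)$, where $\delta(d)\to0$ as $d\to0$. We take $d$ so small that $2\delta(d)\le\delta$.

Define $z^k$ on $[t_k',0]$ by the linear equation
$$\dot z^k=\Pi(u_k-W)-z^k,\qquad z^k(t_k')=\Pi\big(u_k(t_k')-W\big).$$
By (P), the oscillation of $\Pi u_k$ on intervals of any fixed length tends to zero uniformly. Hence $z^k-\Pi(u_k-W)\to0$ uniformly on $[t_k',0]$. It follows that $|z^k|\le\delta$ for large $k$, that $\dot z^k=\Pi(u_k-W^{z^k})\to0$ uniformly, and that \eqref{close} holds on $[t_k',0]$. Also $z^k(0)\to0$. After passing to a subsequence, $z^k(t_k')\to z^*$ with $0<|z^*|\le\delta(d)$.

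Choose $A_k\to\infty$ so slowly that $t_k'+A_k<0$ and $z^k(t_k'+A_k)\to z^*$. Proposition \ref{key}, with the origin of time moved to $t_k'+A_k$, gives
$$|z^*|\le-C_0z_0^* .$$
On the other hand, $W^{z^*}\le W(0)$, so the scale of $W^{z^*}$ is at least $1$. This means that $-z_0^*\le C|z^*|^2$. Thus $1\le CC_0\,\delta(d)$, which is false for small $d$.
\end{proof}

\section{A Priori Estimates of Solutions}

\subsection{Proof of Theorem \ref{T3}}

By scaling and translation we may assume that $r=1$ and $x_0=0$. Fix $t_*$ with $1\le t_*\le T-1$, and let $\E=\E_{0,t_*+1}$. In the spirit of the doubling arguments of \cite{PQS,CGL}, define
$$\eta(x)=(2-|x|)_+^\beta,\qquad M(t)=\sup_{\R^n\times(0,t]}\eta\,u .$$
The function $M$ is continuous and nondecreasing.

\begin{lemma}\label{cost}
There are $M_*,\varepsilon_*>0$, depending only on $n$, $s$ and an upper bound for $\Lambda$, with the following property. Suppose that $1\le t'<t''\le t_*$, that $M(t'')=2M(t')\ge M_*$, and that the supremum $M(t'')$ is attained at time $t''$. Then
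$$\E(t')-\E(t'')\ge\varepsilon_* .$$
\end{lemma}

\begin{proof}
If not, there are solutions $U_k$ with bounded $\Lambda$, and times $t_k'<t_k''$ as in the statement, such that $M_k(t_k'')\to\infty$ and $\E_k(t_k')-\E_k(t_k'')\to0$. Choose $x_k$ with $\eta(x_k)u_k(x_k,t_k'')=M_k(t_k'')$, and define $\lambda_k$ by $\lambda_k^\beta u_k(x_k,t_k'')=W(0)$. Then
$$\frac{2-|x_k|}{\lambda_k}=\Big(\frac{M_k(t_k'')}{W(0)}\Big)^{1/\beta}\to\infty ,$$
and in particular $\lambda_k\to0$. Rescale by setting
$$\tilde U_k(X,t)=\lambda_k^\beta\,U_k\big((x_k,0)+\lambda_kX,\ t_k''+\lambda_k^2t\big),\qquad T_k=\frac{t_k''-t_k'}{\lambda_k^2}.$$
The solution $\tilde U_k$ is defined at least on $(-T_k-\lambda_k^{-2},\lambda_k^{-2})$. By the definition of $M_k$, there are $R_k\to\infty$ such that
\begin{equation}\label{three}
\tilde u_k\le W(0)+o(1)\ \mbox{ in }B_{R_k}\mbox{ for }t\le0,\qquad \tilde u_k(0,0)=W(0),\qquad \tilde u_k(0,-T_k)\le\tfrac12W(0).
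\end{equation}
Lemma \ref{comp} applies to every sequence of time translates of $\tilde U_k$ with final time in $[-T_k,0]$. In particular, \eqref{three} shows that $T_k$ stays away from zero.

The integral of \eqref{mono} in time is invariant under scaling. In the new variables the center $\tilde X_k$ of the Gaussian satisfies $|\tilde X_k|\le2/\lambda_k$, and $\tau\ge\lambda_k^{-2}$ for $t\le0$. Hence, on any bounded set of points $X$ and for large $k$, we have $\rho\ge e^{-2}$ and $|X-\tilde X_k|/\tau\le3\lambda_k$. So, for every bounded $\Omega'\subset\Omega$,
$$\int_{-T_k}^0\int_{\Omega'}\Big|\partial_t\tilde U_k-\frac{(X-\tilde X_k)\cdot\nabla\tilde U_k+\beta\tilde U_k}{2\tau}\Big|^2dm\,dt\to0 .$$
The fraction tends to zero in the sense of distributions along any of the above translates, because they are locally bounded. Their limits are therefore independent of $t$ on the part of the time axis that comes from $[-T_k,0]$. By Lemma \ref{comp} and \eqref{three}, the functions $\tilde u_k$ satisfy (P).

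Proposition \ref{back} now gives $\tilde u_k(0,-T_k)\to W(0)$. This contradicts \eqref{three}.
\end{proof}

Let $M_0=\max\{M_*,M(1)\}$, and suppose that $M(t_*)\ge2^jM_0$ with $j\ge1$. For $0\le i\le j$, let $t_i$ be the first time in $[1,t_*]$ at which $M=2^iM_0$. Lemma \ref{cost} applies to each pair $t_{i-1}<t_i$. Since $0\le\E\le\Lambda$, we get $j\varepsilon_*\le\Lambda$. Thus
$$M(t_*)\le2^{1+\Lambda/\varepsilon_*}\max\{M_*,M(1)\}.$$
As $\one_{B_1}\le\eta\le2^\beta\one_{B_2}$, this proves Theorem \ref{T3}. \qed

\subsection{Proof of Theorem \ref{T1}}

Move the initial time to $T/2$, so that $\Lambda<\infty$. For $t\ge3T/4$, apply Theorem \ref{T3} with $r^2=T-t$ and an arbitrary $x_0$. This gives
$$\|u(\cdot,t)\|_{L^\infty}\le C\Big(\sup_{\R^n\times(0,3T/4]}u+(T-t)^{-\beta/2}\Big).$$
Since $\beta/2=s/(p-1)$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{T2}}

{\em Step 1. The bound.} By \eqref{LD}, $\Lambda\le CD$. We may assume that $U_0\not\equiv0$, since otherwise $u$ vanishes for $t>0$. Formula \eqref{duh} and a continuity argument give $u\le2\|U_0\|_{L^\infty}$ for
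$$0<t\le t_0:=c\,\|U_0\|_{L^\infty}^{-(p-1)/s}.$$
For $t>t_0$, apply Theorem \ref{T3} with $r^2=\min\{t_0,T-t\}$. This proves \eqref{main}.

In the remaining steps $T=\infty$, and so $u$ is bounded for $t>0$.

{\em Step 2. Uniform decay in space.} Let $\ell(t)=\limsup_{|x|\to\infty}\sup_{0<t'\le t}u(x,t')$. Since $U_0$ vanishes at infinity and $u^p\le C'u$, \eqref{duh} gives
$$\ell(t)\le C'\int_0^t\gamma(\tau)\ell(t-\tau)\,d\tau .$$
Hence $\ell\equiv0$. Theorem \ref{T3} then shows that $\limsup_{|x|\to\infty}\sup_{t>0}u(x,t)\le Cr^{-\beta}$ for every $r>0$. Therefore
\begin{equation}\label{decay}
\lim_{|x|\to\infty}\ \sup_{t>0}u(x,t)=0 .
\end{equation}

{\em Step 3. Convergence.} Integrate \eqref{mono} in time and let $T_0\to\infty$. By Fatou's lemma,
$$\int_0^\infty\!\!\int_\Omega U_t^2\,dm\,dt\le\Lambda .$$
By Lemma \ref{comp}, every sequence of translates $u(\cdot,t_k+\cdot)$ with $t_k\to\infty$ has a subsequence that converges locally uniformly to a time-independent element of $\mathcal S$.

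Let $L=\limsup_{t\to\infty}\|u(\cdot,t)\|_{L^\infty}$. If $L=0$, there is nothing more to prove. If $L>0$, then \eqref{decay} and the compactness just noted give a point $\xi$ and times $\bar t_j\to\infty$ with $u(\xi,\bar t_j)\to L$. After a fixed translation and scaling, we may assume that $\xi=0$ and $L=W(0)$.

Let $t_k\to\infty$ be arbitrary, and choose $j_k$ with $\bar t_{j_k}>t_k$. The functions $u(\cdot,\bar t_{j_k}+\cdot)$ on $[t_k-\bar t_{j_k},0]$ satisfy (P), and their values at $(0,0)$ tend to $W(0)$. By Proposition \ref{back}, $u(\cdot,t_k)\to W$ locally uniformly. By \eqref{decay} the convergence is uniform in $\R^n$. This completes the proof. \qed

\end{document}
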